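\documentclass[11pt,a4paper]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\e}{\mathrm e}
\newcommand{\C}{\mathbb C}
\newcommand{\dd}{\mathrm d}
\newcommand{\ddc}{\mathrm{dd}^{\mathrm c}}
\newcommand{\ldim}{\dim_{\log}}

\title{The exceptional set in the transcendental B\'ezout problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We determine how large the set of values at which an entire map violates the B\'ezout estimate can be. For maps to $\C^2$ its logarithmic dimension is at most $1/2$. If $\tau>2\rho>0$, then some map of order at most $\rho$ has fibers of order at least $\tau$ over every point of a given set if and only if that set has logarithmic dimension at most $\rho/\tau$. For maps to $\C^m$, every linear projection of the exceptional set to $\C^{m-1}$ is pluripolar, and the sharp bound for its Hausdorff dimension is $2m-4$.
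\end{abstract}

\section{Introduction}

Let $F\colon\C^N\to\C^m$ be an entire map which is \emph{nondegenerate}, that is, of rank $m$ at some point, and put
\[
  M(r)=\log\max_{|z|\le r}|F(z)|.
\]
For $a\in\C^m$, let $n_F(a,r)$ be the volume of the fiber $F^{-1}(a)$ in the ball $\{|z|<r\}$, counted with multiplicities and divided by the volume of a ball of radius $r$ in $\C^{N-m}$. When $N=m$, this is the number of preimages of $a$ in the ball. We set $n_F(a,r)=\infty$ if the fiber has dimension greater than $N-m$. The function $M$ plays the part of a degree, so B\'ezout's theorem suggests that
\begin{equation}\label{eq:bezout}
  n_F(a,r)=O\bigl(M(\theta r)^m\bigr)\quad\text{as }r\to\infty,\qquad\text{for every }\theta>1.
\end{equation}
For $m=1$ this holds at every value $a$, by Jensen's formula. To find bounds of this kind for $m\ge2$ is the transcendental B\'ezout problem of Griffiths; see \cite{Gri74,Gri76}.

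Cornalba and Shiffman \cite{CS72} constructed a map $\C^2\to\C^2$ of order zero for which $n_F(0,r)$ grows arbitrarily fast. The question then becomes at which values the estimate can fail. Stoll \cite{Sto72} proved a B\'ezout estimate on average, and Carlson \cite{Car76} obtained one, with a larger exponent, for almost every value. By the work of Gruman, \eqref{eq:bezout} holds up to a power of $\log r$ outside a pluripolar set of values; see \cite{Gru77} and \cite[Chapter~5]{LG86}. Molzon, Shiffman and Sibony \cite{MSS81} proved capacity estimates of a similar nature for hyperplane sections of analytic sets.

One can also keep the value fixed and change what is counted. Ji \cite{Ji95}, Li and Taylor \cite{LT96}, Li \cite{Li98} and Ounaies \cite{Oun01} estimated the number of zeros under lower bounds on the Jacobian. Buhovsky, Polterovich, Polterovich, Shelukhin and Stojisavljevi\'c \cite{BPPSS} bounded a coarse count, in which the zeros lying in one component of $\{|F|\le\delta\}$ within the ball are counted once.

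These results leave open how large the set of bad values can really be, and which sets occur. To our knowledge, pluripolarity has remained the best restriction, and it allows Hausdorff dimension $2m-2$. We show that the set is smaller by a full complex dimension, and for $m=2$ we find its exact size. For $\gamma\ge m$, put
\[
  E_\gamma(F)=\Bigl\{a\in\C^m:\limsup_{r\to\infty}\frac{n_F(a,r)}{M(\theta r)^\gamma}=\infty\text{ for some }\theta>1\Bigr\},
\]
so that $E_m(F)$ is the set where \eqref{eq:bezout} fails. The orders of $F$ and of its fibers are
\[
  \rho(F)=\limsup_{r\to\infty}\frac{\log M(r)}{\log r},
  \qquad
  \rho(F,a)=\limsup_{r\to\infty}\frac{\log^+ n_F(a,r)}{\log r}.
\]
For $s>0$, call a set \emph{$s$-null} if it can be covered by countably many balls of radii $\varepsilon_i<1$ with $\sum_i(\log(1/\varepsilon_i))^{-s}$ arbitrarily small. The \emph{logarithmic dimension} $\ldim E$ is the infimum of those $s$ for which $E$ is $s$-null.

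\begin{theorem}\label{thm:main}
Let $N\ge2$.
\begin{enumerate}
\item[\textup{(i)}] Every nondegenerate entire map $F\colon\C^N\to\C^2$ satisfies
\[
  \ldim E_\gamma(F)\le1/\gamma\qquad\text{for all }\gamma\ge2.
\]
\item[\textup{(ii)}] Let $0<2\rho<\tau\le\infty$, and let $E\subset\C^2$ be any set. There is a nondegenerate entire map $F\colon\C^N\to\C^2$ with $\rho(F)\le\rho$ and $\rho(F,a)\ge\tau$ for all $a\in E$ if and only if
\[
  \ldim E\le\rho/\tau.
\]
\end{enumerate}
\end{theorem}

In particular, for two entire functions the estimate \eqref{eq:bezout} holds, with no logarithmic loss, outside a set of logarithmic dimension at most $1/2$. Such a set has Hausdorff dimension zero. There are Cantor sets of every logarithmic dimension, so (ii) shows that the bounds in (i) cannot be lowered. For $\tau\le2\rho$ there is no restriction on $E$ at all; see Remark~\ref{rem:threshold}. The examples for (ii) use only fiber components of dimension $N-2$, so they do not depend on our convention for larger fibers.

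For any number of functions, the estimate holds uniformly along almost every line of values.

\begin{theorem}\label{thm:projection}
Let $F\colon\C^N\to\C^m$ be a nondegenerate entire map, $2\le m\le N$, and let $\pi\colon\C^m\to\C^{m-1}$ be linear and surjective. There is a pluripolar set $P\subset\C^{m-1}$ such that
\[
  \limsup_{r\to\infty}\ \sup_{a\in\pi^{-1}(b)}\frac{n_F(a,r)}{M(\theta r)^m}\le C(N,\theta)
\]
for all $b\notin P$ and $\theta>1$. In particular, $\pi(E_m(F))$ is pluripolar.
\end{theorem}

\begin{corollary}\label{cor:dimension}
For $F$ as in Theorem~\ref{thm:projection}, the set $E_m(F)$ has Hausdorff dimension at most $2m-4$. For all $2\le m\le N$, equality holds for some map of finite order.
\end{corollary}

For $m\ge3$ we do not obtain a characterization as precise as Theorem~\ref{thm:main}(ii).

The proofs locate the failure of \eqref{eq:bezout} on the ramification divisor. Take $N=m=2$ and $F=(f,g)$, rescale the ball of radius $r$ to the unit ball, and write $T=M(\theta r)$. If $g-a_2$ has very many zeros on the curve $\{f=a_1\}$, then it is very small on that curve, in the mean. By a form of the lemma on the logarithmic derivative, so is its derivative along the curve, and hence so is the Jacobian $J$. This last statement no longer involves $a_2$, which is the reason for Theorem~\ref{thm:projection}.

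The symmetry of the Green function now lets us exchange the roles of $J$ and $f-a_1$. We arrive at an inequality of the form
\[
  n_F(a,r)\le C\Bigl(T^2+\int_{\{J=0\}}\log^+\frac1{|F-a|}\Bigr),
\]
where the integral is taken with respect to area in a slightly larger ball. The remainder is the logarithmic potential of a measure of mass $O(T)$. For an arbitrary measure this would only give logarithmic dimension one. Here, however, the measure comes from a complex curve, on which the Sobolev inequality holds with a universal constant. An iteration of De Giorgi--Moser type then shows that the potential obeys the same covering estimate as that of $O(T)$ unit point masses. This gives the exponent $1/\gamma$.

The converse builds on the example of \cite{CS72}. We prescribe $F$ on a sequence of parallel lines, making it a constant plus a very small monomial of high degree on each. The degree is then attained over a whole ball of values, and these balls can be chosen to cover a given set infinitely often.

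The analytic estimates are gathered in Section~\ref{sec:prelim}. In Section~\ref{sec:main} we apply them to entire maps and prove the three results above.

\section{Preliminaries}\label{sec:prelim}

We need some integral estimates for plurisubharmonic functions, two inequalities on analytic cycles, and a criterion for pluripolarity. Our normalization is
\[
  \ddc=\frac{\mathrm i}{\pi}\partial\bar\partial,\qquad \beta=\tfrac12\ddc|z|^2.
\]
We write $B(a,\varepsilon)$ for an open ball and $B(\varrho)=B(0,\varrho)$.

A \emph{$p$-cycle} $Y$ is a locally finite sum, with positive integer coefficients, of irreducible analytic sets of dimension $p$. Its current of integration is $[Y]$, and $\sigma_Y=[Y]\wedge\beta^p$ is a fixed multiple of its volume measure. The gradient along the regular part of $Y$ is denoted by $\nabla_Y$. If $F^{-1}(a)$ has dimension at most $N-m$, it defines an $(N-m)$-cycle $Z_a$, possibly zero, and
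\[
  n_F(a,r)=r^{-2(N-m)}\sigma_{Z_a}(B(r)).
\]
This is nondecreasing in $r$, by Lelong's theorem. The cycle $Z_a$ is unchanged by a linear change of coordinates in $\C^m$, and King's formula gives
\begin{equation}\label{eq:king}
  [Z_a]=\lim_{\varepsilon\to0}\bigl(\tfrac12\ddc\log(|F-a|^2+\varepsilon)\bigr)^m.
\end{equation}
For these facts, and for the Poincar\'e--Lelong formula on a cycle, see \cite[Chapter~III]{Dem} and \cite[Chapters~2 and~3]{Chi89}.

\begin{lemma}\label{lem:psh}
Let $B\Subset B'\Subset B''$ be concentric balls in $\C^N$, and let $u,v\le0$ be plurisubharmonic on $B''$ and not identically $-\infty$. Let $V$ be a bounded plurisubharmonic function on $B'$, and let $1\le q\le N$. With a constant $C$ depending only on the balls,
\begin{align}
  \|v\|_{L^1(B')}&\le C\,\bigl|\sup\nolimits_Bv\bigr|,\label{eq:L1}\\
  \int_B\ddc v\wedge\beta^{N-1}&\le C\|v\|_{L^1(B')},\label{eq:mass}\\
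  \int_B(-v)(\ddc V)^q\wedge\beta^{N-q}&\le C\|v\|_{L^1(B')}\|V\|_{L^\infty(B')}^q,\label{eq:cln}\\
  \int_B(-v)\,\ddc u\wedge\beta^{N-1}&\le\int_{B'}(-u)\,\ddc v\wedge\beta^{N-1}+C\|u\|_{L^1(B')}\|v\|_{L^1(B')}.\label{eq:reciprocity}
\end{align}
\end{lemma}

\begin{proof}
By homogeneity, \eqref{eq:L1} follows from the compactness theorem for subharmonic functions \cite[Theorem~3.2.12]{Hor94}. Integration against a cutoff function gives \eqref{eq:mass}, and \eqref{eq:cln} is the Chern--Levine--Nirenberg inequality in the form of \cite[Chapter~III, Proposition~3.11]{Dem}.

For \eqref{eq:reciprocity}, note that $\mu_u=\ddc u\wedge\beta^{N-1}$ is a fixed multiple of $\Delta u$. The Riesz decomposition on $B'$ \cite[Section~4.4]{AG01} reads
\[
  -u=\mathcal G\mu_u+H_u,\qquad -v=\mathcal G\mu_v+H_v,
\]
where $\mathcal G$ is the suitably normalized Green operator of $B'$ and $H_u,H_v\ge0$ are harmonic. The Green kernel is positive and symmetric, so
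\[
  \int_B\mathcal G\mu_v\,\dd\mu_u\le\int_{B'}\mathcal G\mu_u\,\dd\mu_v\le\int_{B'}(-u)\,\dd\mu_v.
\]
Since $0\le H_v\le-v$, the mean value property gives $\sup_BH_v\le C\|v\|_{L^1(B')}$. Thus \eqref{eq:mass}, applied to $u$, bounds $\int_BH_v\,\dd\mu_u$ by the last term in \eqref{eq:reciprocity}.
\end{proof}

In the next two lemmas, $B'\subset\C^N$ is a ball centered at $0$, $Y$ is a $p$-cycle near $\overline{B'}$ with $p\ge1$, and
\[
  w=c-\log|h|,
\]
where $c\in\mathbb R$ and $h\not\equiv0$ is a holomorphic map from a neighborhood of $\overline{B'}$ to some $\C^k$. It is essential that the constants do not depend on $Y$.

\begin{lemma}\label{lem:energy}
Suppose that $w\ge x_0$ on $B'$, and let $\psi\ge0$ be a bounded, nondecreasing, concave $C^2$ function on $[x_0,\infty)$. If $B(\varrho+\delta)\subset B'$, then
\[
  \int_{B(\varrho)\cap\{h\ne0\}}|\psi''(w)|\,|\nabla_Yw|^2\,\dd\sigma_Y\le\frac{C(N)}{\delta^2}\int_{B(\varrho+\delta)}\psi(w)\,\dd\sigma_Y.
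\]
\end{lemma}

\begin{proof}
The function $\varphi=-\psi(w)$ is a bounded, convex, nondecreasing function of $\log|h|$. Hence it is continuous and plurisubharmonic, and $\ddc\varphi\wedge[Y]\wedge\beta^{p-1}$ is a positive measure. On $\{h\ne0\}$ we have $\ddc\varphi\ge|\psi''(w)|\,\dd w\wedge\dd^{\mathrm c}w$. There the measure dominates a fixed positive multiple of $|\psi''(w)|\,|\nabla_Yw|^2\sigma_Y$.

Choose $0\le\chi\in C_c^\infty(B(\varrho+\delta))$, equal to $1$ on $B(\varrho)$, with second derivatives bounded by $C(N)\delta^{-2}$. The claim follows from
\[
  \int\chi\,\ddc\varphi\wedge[Y]\wedge\beta^{p-1}=\int\varphi\,\ddc\chi\wedge[Y]\wedge\beta^{p-1}.\qedhere
\]
\end{proof}

A $p$-cycle minimizes volume, so it is a stationary varifold of real dimension $2p$ with density at least one. The Sobolev inequality of Michael and Simon \cite{MS73}, in the version for varifolds \cite[Theorem~18.6]{Sim83}, therefore gives
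\begin{equation}\label{eq:sobolev}
  \Bigl(\int\eta^{\frac{2p}{2p-1}}\,\dd\sigma_Y\Bigr)^{\frac{2p-1}{2p}}\le C(N)\int|\nabla_Y\eta|\,\dd\sigma_Y,
  \qquad 0\le\eta\in C_c^1(B').
\end{equation}
We deduce that once the superlevel sets of $w$ have small volume, the higher levels add little to its integral.

\begin{lemma}\label{lem:truncation}
Let $B\Subset B'$ be a concentric ball, and let $s,\lambda>0$. Suppose that $w\ge0$ on $B'$ and
\begin{equation}\label{eq:tail}
  \sigma_Y\bigl(B'\cap\{w>t\}\bigr)\le(\lambda/t)^s\qquad\text{for all }t\ge\lambda.
\end{equation}
Then, with $C$ depending only on $s$ and the two balls,
\[
  \int_Bw\,\dd\sigma_Y\le C\int_{B'}\min\{w,\lambda\}\,\dd\sigma_Y.
\]
\end{lemma}

\begin{proof}
Put $I(t,\varrho)=\int_{B(\varrho)}\min\{w,t\}\,\dd\sigma_Y$. Let $t\ge2\lambda$ and $B(\varrho+2\delta)\subset B'$, and abbreviate $I=I(t,\varrho+2\delta)$. The set $S=B(\varrho+\delta)\cap\{w>t/2\}$ satisfies
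\begin{equation}\label{eq:S}
  t\,\sigma_Y(S)\le2I,\qquad \sigma_Y(S)\le(2\lambda/t)^s.
\end{equation}
Apply Lemma~\ref{lem:energy} with $\psi(x)=t(1-\e^{-x/t})$. Since $\psi(x)\le\min\{x,t\}$, and $|\psi''|\ge1/(\e t)$ on $[0,t]$, we obtain
\begin{equation}\label{eq:energy}
  \int_{B(\varrho+\delta)\cap\{w<t\}}|\nabla_Yw|^2\,\dd\sigma_Y\le Ct\delta^{-2}I.
\end{equation}

Fix a smooth function $\kappa$ with values in $[0,1]$ which vanishes on $(-\infty,1/2]$ and equals $1$ on $[1,\infty]$. Choose $\chi\in C_c^\infty(B(\varrho+\delta))$ with $0\le\chi\le1$, $\chi=1$ on $B(\varrho)$ and $|\nabla\chi|\le C/\delta$. The function $\eta=t\chi\,\kappa(w/t)$ is smooth, also at the zeros of $h$, and it vanishes outside $S$. By the Cauchy--Schwarz inequality, \eqref{eq:energy} and the first bound in \eqref{eq:S},
\[
  \int|\nabla_Y\eta|\,\dd\sigma_Y\le C\delta^{-1}t\,\sigma_Y(S)+C\sigma_Y(S)^{1/2}\bigl(t\delta^{-2}I\bigr)^{1/2}\le C\delta^{-1}I.
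\]
H\"older's inequality and \eqref{eq:sobolev} then give $\int\eta\,\dd\sigma_Y\le C\sigma_Y(S)^{1/(2p)}\delta^{-1}I$. On $B(\varrho)$ we have $\min\{w,2t\}\le\min\{w,t\}+\eta$. By the second bound in \eqref{eq:S}, it follows that
\begin{equation}\label{eq:step}
  I(2t,\varrho)\le\Bigl(1+C\delta^{-1}(2\lambda/t)^{s/(2p)}\Bigr)I(t,\varrho+2\delta).
\end{equation}

For $k\ge0$, let $t_k=2^{k+1}\lambda$ and $\delta_k=\delta_0(k+1)^{-2}$, where $\delta_0$ is chosen so that $2\sum_k\delta_k$ is the difference of the radii of $B'$ and $B$. Let $\varrho_0$ be the radius of $B'$, and put $\varrho_{k+1}=\varrho_k-2\delta_k$. Then \eqref{eq:step} gives
\[
  I(t_{k+1},\varrho_{k+1})\le\bigl(1+C(k+1)^22^{-ks/(2p)}\bigr)I(t_k,\varrho_k).
\]
The product of these factors converges, and $I(t_0,\varrho_0)\le2I(\lambda,\varrho_0)$. Monotone convergence finishes the proof.
\end{proof}

Let $K\subset\C^q$ be compact and not pluripolar. Write $V_K$ for its regularized Siciak extremal function, and put $A(K)=\max_{|b|\le1}V_K(b)$. Then $V_K$ is plurisubharmonic, decreases as $K$ increases, vanishes on the interior of $K$, and satisfies
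\begin{equation}\label{eq:extremal}
  0\le V_K(b)\le A(K)+\log^+|b|.
\end{equation}
Moreover, $\mu_K=(\ddc V_K)^q$ is a probability measure on $K$; see \cite[Chapter~5]{Kli91}.

\begin{lemma}\label{lem:pluripolar}
Let $U_k\subset\C^q$, $k\ge1$, be open sets such that $A(K)\ge2^k$ for every nonpluripolar compact set $K\subset U_k$. Then the points lying in infinitely many $U_k$ form a pluripolar set.
\end{lemma}

\begin{proof}
Discard the empty sets. Exhaust $U_k$ by compact sets $K_j$ with nonempty interior, each contained in the interior of the next. The functions $V_{K_j}$ decrease to a plurisubharmonic function $W_k\ge0$ which vanishes on $U_k$. By upper semicontinuity, its maximum on the closed unit ball is $A_k=\lim_jA(K_j)\ge2^k$.

The function $u_k=W_k-A_k$ satisfies $u_k\le\log^+|b|$, has maximum $0$ on the closed unit ball, and is at most $-2^k$ on $U_k$. By \eqref{eq:L1}, the sequence $(u_k)$ is bounded in $L^1_{\mathrm{loc}}$. Hence $\sum_kk^{-2}u_k$ is plurisubharmonic and not identically $-\infty$. It equals $-\infty$ at every point lying in infinitely many $U_k$.
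\end{proof}

\section{The exceptional set}\label{sec:main}

\subsection{An estimate along lines of values}\label{sec:lines}

Fix a nondegenerate entire map $F\colon\C^N\to\C^m$ with $m\ge2$, and an $m\times m$ minor $J_F\not\equiv0$ of its Jacobian matrix. The function $|J_F|$ does not change under a unitary change of coordinates in $\C^m$. Fix also $\theta>1$, and put
\[
  B_i=B\Bigl(1+\frac{i(\theta-1)}8\Bigr),\qquad 0\le i\le8.
\]
Except in Section~\ref{sec:examples}, the letter $C$ denotes constants depending only on $N$ and $\theta$. Given $r>0$, write
\[
  G(z)=F(rz),\qquad J(z)=r^mJ_F(rz),\qquad T=M(\theta r).
\]
Thus $J$ is a minor of $\dd G$, and $|G|\le\e^T$ on $B_8$.

We always take $r$ so large that
\begin{equation}\label{eq:large}
  T\ge4,\qquad \sup_{B_7}\|\dd G\|\le\e^{2T},\qquad \sup_{B_0}|J|\ge1,\qquad \sup_{B_0}|\ell\circ G-c|\ge1
\end{equation}
for all linear forms $\ell$ of norm one and all $c\in\C$. This is possible. Indeed, $T\to\infty$ as $r\to\infty$, and the second condition then follows from Cauchy's inequalities. For the last two, choose $z_0$ with $J_F(z_0)\ne0$. At the point $z_0/r$ we have $|J|\ge c_0r^m$ and $|\dd(\ell\circ G)|\ge c_0r$, with $c_0>0$ independent of $r$ and $\ell$, and Cauchy's inequalities apply again.

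Let $R$ be the divisor of $J$, and define
\[
  v=\log|J|-(2m+1)T.
\]
By \eqref{eq:large}, \eqref{eq:L1} and \eqref{eq:mass},
\begin{equation}\label{eq:v}
  v\le-T\ \text{ on }B_7,\qquad \|v\|_{L^1(B_6)}\le CT,\qquad \sigma_R(B_5)\le CT.
\end{equation}

Let $\pi\colon\C^m\to\C^{m-1}$ be given by the first $m-1$ coordinates of some unitary coordinate system. We call $b\in\C^{m-1}$ \emph{admissible} for $\pi$ if no irreducible component of $(\pi\circ F)^{-1}(b)$ lies in $\{J_F=0\}$. This notion does not depend on $r$.

\begin{lemma}\label{lem:admissible}
The points which are not admissible for $\pi$ form a pluripolar subset of $\C^{m-1}$.
\end{lemma}

\begin{proof}
Decompose $\{J_F=0\}$ into countably many connected, locally closed complex submanifolds $S$ such that $\pi\circ F|_S$ has constant rank. Every component of a fiber of $\pi\circ F$ has dimension at least $N-m+1$. So if $b$ is not admissible, its fiber meets some $S$ in a set of at least this dimension. The rank on that $S$ is at most $(N-1)-(N-m+1)=m-2$. The image of such an $S$ is a countable union of complex submanifolds of dimension at most $m-2$, and is therefore pluripolar.
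\end{proof}

On $\{J\ne0\}$ the map $\pi\circ G$ is a submersion, so $X_b=(\pi\circ G)^{-1}(b)$ is a manifold of dimension $N-m+1$ there. For every $b\in\C^{m-1}$, put
\[
  \Lambda_r(b)=\int_{B_2\cap\{J\ne0\}}(-v)\,\dd\sigma_{X_b}\in[0,\infty].
\]
This single quantity controls all the fibers over the line $\pi^{-1}(b)$.

\begin{proposition}\label{prop:line}
If $b$ is admissible for $\pi$, then
\[
  n_F(a,r)\le C\Lambda_r(b)\qquad\text{for every }a\in\pi^{-1}(b).
\]
\end{proposition}

\begin{proof}
Write $X=X_b$, $p=N-m+1$ and $h=G_m-a_m$. By admissibility, $X\cap\{J\ne0\}$ is dense in $X$. Hence $X$ is a $p$-cycle whose components have multiplicity one, and $\sigma_X(\{J=0\})=0$. At a point of $X\cap\{J\ne0\}$, the restriction $\dd_Xh$ of $\dd h$ to the tangent space of $X$ satisfies
\begin{equation}\label{eq:tangential}
  |\dd_Xh|=\frac{|\dd G_1\wedge\dots\wedge\dd G_m|}{|\dd G_1\wedge\dots\wedge\dd G_{m-1}|}\ge\frac{|J|}{\|\dd G\|^{m-1}}>0.
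\end{equation}
So $h$ is nonconstant on each component of $X$. The fiber $G^{-1}(a)$ therefore has dimension at most $N-m$, and its current is $\ddc\log|h|\wedge[X]$.

If $|a|>\e^T$, then $n_F(a,r)=0$. Otherwise $|h|\le2\e^T$ on $B_8$, and $w=2T-\log|h|$ is at least $1$ there. Choose $0\le\chi\in C_c^\infty(B_1)$ equal to $1$ on $B_0$. Then
\begin{equation}\label{eq:jensen}
  n_F(a,r)\le\int(-w)\,\ddc\chi\wedge[X]\wedge\beta^{p-1}\le C\int_{B_1}w\,\dd\sigma_X.
\end{equation}

Put $Q=w^{-3}|\nabla_Xw|^2=w^{-3}|\dd_Xh|^2/|h|^2$, which is defined $\sigma_X$-almost everywhere on $B_8$. Lemma~\ref{lem:energy} with $\psi(x)=1-1/x$ on $[1,\infty)$, together with $-v\ge1$, gives
\begin{equation}\label{eq:Q}
  \int_{B_1}Q\,\dd\sigma_X\le C\sigma_X(B_2)\le C\Lambda_r(b).
\end{equation}
By \eqref{eq:tangential} and \eqref{eq:large}, we have $\log|\dd_Xh|\ge v$ almost everywhere on $X\cap B_1$. Since $3\log w\le w+1$, it follows that
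\[
  Q-1\ge\log Q=2w-3\log w-4T+2\log|\dd_Xh|\ge w-1-4T+2v.
\]
As $T\le-v$, this gives $w\le Q-6v$. Insert this in \eqref{eq:jensen} and use \eqref{eq:Q}.
\end{proof}

\subsection{The ramification divisor}

In this subsection and the next, $m=2$. Let $D$ be the set of values whose fiber under $F$ contains a hypersurface. Along such a hypersurface $\dd F$ has rank at most one, so it is a union of irreducible components of $\{J_F=0\}$. Hence $D$ is countable.

\begin{proposition}\label{prop:remainder}
For every $a\in\C^2\setminus D$,
\[
  n_F(a,r)\le C\Bigl(T^2+\int_{B_3}\log^+\frac1{|G-a|}\,\dd\sigma_R\Bigr).
\]
\end{proposition}

\begin{proof}
We may assume that $|a|\le\e^T$. For a linear form $\ell$ of norm one, put
\[
  u_\ell=\log|\ell(G-a)|-2T.
\]
Then $u_\ell\le0$ on $B_8$, and $\sup_{B_0}u_\ell\ge-2T$ by \eqref{eq:large}. Hence $\|u_\ell\|_{L^1(B_3)}\le CT$ by \eqref{eq:L1}.

Since $a\notin D$, no component of $\{J_F=0\}$ lies in $\{\ell(F-a)=0\}$ for two independent forms $\ell$. Thus $\ell(a)$ is admissible for $\pi=\ell$, unless $\ell$ belongs to one of countably many complex lines. In the admissible case, $\sigma_{X_{\ell(a)}}=\ddc u_\ell\wedge\beta^{N-1}$. Also $\sigma_R=\ddc v\wedge\beta^{N-1}$. So Proposition~\ref{prop:line}, \eqref{eq:reciprocity} and \eqref{eq:v} give
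\[
  n_F(a,r)\le C\int_{B_2}(-v)\,\ddc u_\ell\wedge\beta^{N-1}\le C\int_{B_3}(-u_\ell)\,\dd\sigma_R+CT^2.
\]

Now average over the unit sphere of linear forms. For $x\in\C^2\setminus\{0\}$, the quotient $|\ell(x)|^2/|x|^2$ is uniformly distributed on $[0,1]$, so the mean of $\log|\ell(x)|$ is $\log|x|-\frac12$. The mean of $-u_\ell$ is therefore $2T+\frac12-\log|G-a|$. The result follows from Tonelli's theorem and the bound $\sigma_R(B_3)\le CT$.
\end{proof}

\subsection{Evaluation of the logarithmic dimension}

We first cover the bad values at a single radius, in the manner of Cartan's lemma.

\begin{lemma}\label{lem:cover}
Let $0<s<1$ and $\lambda\ge T^2$. There are countably many balls in $\C^2$, of radii $\varepsilon_i<1$, such that
\begin{equation}\label{eq:content}
  \sum_i\Bigl(\log\frac1{\varepsilon_i}\Bigr)^{-s}\le CT\lambda^{-s},
\end{equation}
and $n_F(a,r)\le C_s\lambda$ for every $a\notin D$ outside these balls. Here $C_s$ depends only on $N$, $\theta$ and $s$.
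\end{lemma}

\begin{proof}
Let $\nu$ be the image under $G$ of the restriction of $\sigma_R$ to $B_4$. Its mass is at most $CT$, by \eqref{eq:v}. Call $a\in\C^2$ \emph{heavy} if
\[
  \nu\bigl(B(a,\e^{-t/2})\bigr)>(\lambda/t)^s\qquad\text{for some }t\ge4T.
\]
By the Vitali covering lemma \cite[Theorem~2.1]{Mat95}, there are disjoint balls $B(a_i,\e^{-t_i/2})$ of this kind whose fivefold enlargements cover all heavy points. Since $t_i\ge16$, the balls with centers $a_i$ and radii $\varepsilon_i=\e^{-t_i/4}$ also cover them. Disjointness gives $\sum_i(\lambda/t_i)^s\le CT$, which implies \eqref{eq:content}.

Suppose that $a\notin D$ is not heavy. We may assume that $|a|\le\e^T$, so that $w=2T-\log|G-a|$ is nonnegative on $B_8$. If $w>t\ge4T$, then $|G-a|<\e^{-t/2}$. Hence
\[
  \sigma_R\bigl(B_4\cap\{w>t\}\bigr)\le(\lambda/t)^s\qquad\text{for }t\ge4T.
\]
Since $\lambda\ge4T$, Lemma~\ref{lem:truncation} applies to $Y=R$ and the balls $B_3\Subset B_4$. It yields
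\[
  \int_{B_3}w\,\dd\sigma_R\le C_s\int_{B_4}\min\{w,\lambda\}\,\dd\sigma_R
  \le C_s\Bigl(4T\sigma_R(B_4)+\int_{4T}^\lambda\Bigl(\frac\lambda t\Bigr)^s\dd t\Bigr).
\]
The last bracket is at most $CT^2+\lambda/(1-s)$. As $\log^+(1/|G-a|)\le w$ and $T^2\le\lambda$, Proposition~\ref{prop:remainder} completes the proof.
\end{proof}

The function $M$ is continuous, increasing and unbounded. For large $k$, choose $r_k$ with $M(\theta r_k)=2^k$. For any $m$, the monotonicity of $n_F(a,\cdot)$ gives
\begin{equation}\label{eq:dyadic}
  \frac{n_F(a,r)}{M(\theta r)^\gamma}\le2^\gamma\,\frac{n_F(a,r_k)}{2^{k\gamma}}\qquad\text{for }r_{k-1}\le r\le r_k.
\end{equation}

\begin{proposition}\label{prop:upper}
If $m=2$ and $\gamma\ge2$, then $\ldim E_\gamma(F)\le1/\gamma$.
\end{proposition}

\begin{proof}
Fix $s$ with $1/\gamma<s<1$. Apply Lemma~\ref{lem:cover} with $r=r_k$, $T=2^k$ and $\lambda=2^{k\gamma}$, and let $U_k$ be the union of the resulting balls. The sum in \eqref{eq:content} is at most $C2^{k(1-\gamma s)}$, which is summable in $k$. Hence the points lying in infinitely many $U_k$ form an $s$-null set.

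Every other point $a\notin D$ satisfies $n_F(a,r_k)\le C_s2^{k\gamma}$ for large $k$, and so $n_F(a,r)=O(M(\theta r)^\gamma)$ by \eqref{eq:dyadic}. In the definition of $E_\gamma(F)$ it suffices to consider rational $\theta$. Points are $s$-null, and so are countable unions of $s$-null sets. Therefore $E_\gamma(F)$ is $s$-null.
\end{proof}

\subsection{Maps with prescribed exceptional values}\label{sec:examples}

In this subsection, the positive constants $c$ and $C$ may depend on the data of the following proposition, but not on the index $j$.

\begin{proposition}\label{prop:example}
Let $\rho>0$. For $j\ge1$, let $\xi_j\in\C^2$ and $L_j\in\mathbb R$ satisfy
\[
  |\xi_j|\le j,\qquad L_j\ge\max\{j^2,3\}.
\]
There is a nondegenerate entire map $F\colon\C^2\to\C^2$ with $M(r)=O(r^\rho)$ and the following property. For all large $j$, every $a\in B(\xi_j,\e^{-L_j})$ has at least $L_j/(\log L_j)^2$ isolated preimages, counted with multiplicities, in $B(2j^{1/\rho})$.
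\end{proposition}

\begin{proof}
Put $\varrho_p=2^{p/\rho}$ and
\begin{equation}\label{eq:phi}
  \phi(x)=\prod_{p\ge0}\Bigl(1-(x/\varrho_p)^{2^p}\Bigr),\qquad x\in\C.
\end{equation}
The zeros of $\phi$ are simple. Label those on the circle $|x|=\varrho_p$ as $x_j$, $2^p\le j<2^{p+1}$, so that $|x_j|\le j^{1/\rho}$. For $|x|\le\varrho_q$,
\[
  \log|\phi(x)|\le\sum_{p\le q}\Bigl(1+\frac{2^p(q-p)}\rho\Bigr)\log2+\sum_{p>q}2^{-2^p/\rho}\le C2^q.
\]
Hence $\log|\phi(x)|\le C(1+|x|^\rho)$ on $\C$.

On the circle $|x|=\varrho_p$, the $q$th factor in \eqref{eq:phi} has modulus at least $1-2^{-2^q/\rho}$ if $q>p$, and at least $2^{2^q/\rho}(1-2^{-2^q/\rho})$ if $q<p$. So for $2^p\le j<2^{p+1}$ we have $|\phi'(x_j)|\ge c\,2^p\varrho_p^{-1}2^{(2^p-1)/\rho}$, and consequently
\begin{equation}\label{eq:derivative}
  |\phi'(x_j)|\ge c\,\e^{cj}.
\end{equation}
The entire functions
\[
  \phi_j(x)=\frac{\phi(x)}{\phi'(x_j)(x-x_j)}
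\]
satisfy $\phi_j(x_i)=\delta_{ij}$. By the maximum principle, $|\phi(x)/(x-x_j)|\le\max_{|x'-x|\le2}|\phi(x')|$. Together with \eqref{eq:derivative}, this gives
\begin{equation}\label{eq:lagrange}
  \sum_jj\,|\phi_j(x)|\le\exp\bigl(C(1+|x|^\rho)\bigr),
\end{equation}
and the series converges locally uniformly.

Write $\xi_j=(\xi_j',\xi_j'')$ and $d_j=\lceil L_j/(\log L_j)^2\rceil$. Define $F(x,y)=(f(x),g(x,y))$ by
\[
  f(x)=\alpha\phi(x)+\sum_j\xi_j'\,\phi_j(x),
  \qquad
  g(x,y)=\sum_j\bigl(\xi_j''+\e^{-L_j/2}y^{d_j}\bigr)\phi_j(x).
\]
We choose $\alpha\in\C$ so that $|f'(x_j)|\ge1$ for all $j$. The $j$th condition excludes a disc of radius $1/|\phi'(x_j)|$. These discs have finite total area by \eqref{eq:derivative}, so such an $\alpha$ exists.

If $r\ge1$ and $|y|\le r$, then
\[
  \log\bigl|\e^{-L_j/2}y^{d_j}\bigr|\le\log r+L_j\Bigl(\frac{\log r}{(\log L_j)^2}-\frac12\Bigr)\le\bigl(1+\e^{\sqrt{2\log r}}\bigr)\log r,
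\]
because the middle bracket is positive only when $L_j<\e^{\sqrt{2\log r}}$. The right-hand side is $o(r^\rho)$ and does not depend on $j$. By \eqref{eq:lagrange}, $F$ is entire and $M(r)=O(r^\rho)$. Moreover,
\[
  F(x_j,y)=\xi_j+\bigl(0,\e^{-L_j/2}y^{d_j}\bigr),
\]
so the Jacobian $f'\,\partial_yg$ does not vanish at $(x_1,1)$.

Let $j$ be large, put $\varepsilon=\e^{-L_j}\le\e^{-j^2}$, and let $a=(a_1,a_2)\in B(\xi_j,\varepsilon)$. By Cauchy's inequalities, $|f''|$ and $|\partial_xg|$ are at most $\e^{Cj}$ for $|x-x_j|\le1$ and $|y|\le1$. On the circle $|x-x_j|=2\varepsilon$,
\[
  \bigl|f(x)-a_1-f'(x_j)(x-x_j)\bigr|\le\varepsilon+2\e^{Cj}\varepsilon^2<2\varepsilon\le\bigl|f'(x_j)(x-x_j)\bigr|.
\]
By Rouch\'e's theorem, $f-a_1$ has a simple zero $x_*$ with $|x_*-x_j|<2\varepsilon$. On the circle $|y|=1$,
\[
  \bigl|g(x_*,y)-a_2-\varepsilon^{1/2}y^{d_j}\bigr|\le(1+2\e^{Cj})\,\varepsilon<\varepsilon^{1/2}.
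\]
Thus $g(x_*,\cdot)-a_2$ has exactly $d_j$ zeros in the unit disc. They give isolated points of $F^{-1}(a)$ with the same multiplicities, and these points lie in $B(2j^{1/\rho})$ for large $j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (i) is Proposition~\ref{prop:upper}. For the necessity in (ii), let $F$ be a map as stated, and let $2\le\gamma<\tau/\rho$. If $a\notin E_\gamma(F)$, then $\rho(F,a)\le\gamma\rho<\tau$. Hence $E\subset E_\gamma(F)$, and $\ldim E\le1/\gamma$ by (i). Now let $\gamma$ tend to $\tau/\rho$.

Conversely, suppose that $\ldim E\le\rho/\tau$. Choose $s_k\in(\rho/\tau,1/2)$, $k\ge1$, with $s_k\to\rho/\tau$. The set $E\cap B(k)$ is $s_k$-null. Cover it by balls $B(\xi_{k,i},\varepsilon_{k,i})$, $i=1,2,\dots$, each of which meets it, such that $\varepsilon_{k,i}<1$ and
\[
  \sum_i\Bigl(\log\frac1{\varepsilon_{k,i}}\Bigr)^{-s_k}\le2^{-k-1}.
\]
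Number them so that the radii are nonincreasing. Then
\[
  |\xi_{k,i}|\le k+1\le2^k,\qquad \log\frac1{\varepsilon_{k,i}}\ge(2^{k+1}i)^{1/s_k}.
\]
For $j=2^k(2i-1)$, put $\xi_j=\xi_{k,i}$ and $L_j=j^{1/s_k}$, so that $B(\xi_j,\e^{-L_j})\supset B(\xi_{k,i},\varepsilon_{k,i})$. For the indices $j$ not used in this way, put $\xi_j=0$ and $L_j=3j^2$. Let $F$ be given by Proposition~\ref{prop:example}.

Let $a\in E$. For each $k>|a|$ there is a $j\ge2^k$ with $L_j=j^{1/s_k}$ and $a\in B(\xi_j,\e^{-L_j})$. Along these indices, as $k\to\infty$,
\[
  \frac{\log n_F(a,2j^{1/\rho})}{\log(2j^{1/\rho})}\ge\frac{\log L_j-2\log\log L_j}{\log2+\rho^{-1}\log j}=(1+o(1))\frac\rho{s_k}\longrightarrow\tau.
\]
This settles the case $N=2$. For $N>2$, compose $F$ with the projection $\C^N\to\C^2$. An isolated preimage in $B(r)$ becomes an affine subspace of dimension $N-2$, which contributes at least $(3/4)^{N-2}$ times its multiplicity to the counting function at radius $2r$. So the lower bound on the orders persists.
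\end{proof}

\begin{remark}\label{rem:threshold}
The condition $\tau>2\rho$ cannot be relaxed. Estimating the factors of \eqref{eq:phi} as above shows that the minimum of $|\phi|$ on the circle $|x|=2^{(p+1/2)/\rho}$ tends to infinity with $p$. By Rouch\'e's theorem, $\phi$ takes any given value exactly $2^{p+1}-1$ times inside this circle when $p$ is large. Hence $F(x,y)=(\phi(x),\phi(y))$ has order at most $\rho$, while $\rho(F,a)\ge2\rho$ for every $a\in\C^2$.
\end{remark}

\subsection{Higher codimension}

We return to an arbitrary $m\ge2$ and to the notation of Section~\ref{sec:lines}. As in the capacity arguments of \cite{MSS81,LG86}, we average over a set of bad parameters. Proposition~\ref{prop:line} allows us to do so in $\C^{m-1}$ instead of $\C^m$.

\begin{proof}[Proof of Theorem~\ref{thm:projection}]
After a linear change of coordinates in $\C^{m-1}$, we may assume that $\pi$ is as in Section~\ref{sec:lines}. It suffices to find $P$ for a fixed $\theta$, since we can then take the union over rational $\theta$.

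The map $\pi\circ G$ is a submersion on $\Omega=B_2\cap\{J\ne0\}$. So for $\chi\in C_c(\Omega)$, the function $b\mapsto\int\chi\,\dd\sigma_{X_b}$ is continuous and has compact support. If $V$ is a locally bounded plurisubharmonic function on $\C^{m-1}$, then
\begin{equation}\label{eq:fubini}
  \int_{\C^{m-1}}\Bigl(\int\chi\,\dd\sigma_{X_b}\Bigr)(\ddc V)^{m-1}(b)
  =\int_\Omega\chi\,\bigl(\ddc(V\circ\pi\circ G)\bigr)^{m-1}\wedge\beta^{N-m+1}.
\end{equation}
For smooth $V$ this is Fubini's theorem. The general case follows by regularization and the Bedford--Taylor theorem on decreasing limits \cite[Chapter~III, Theorem~3.7]{Dem}.

Let nonnegative functions $\chi\in C_c(\Omega)$ increase to $-v$, which is positive and continuous on $\Omega$. This shows that $\Lambda_r$ is lower semicontinuous. Now take $V=V_K$, where $K\subset\C^{m-1}$ is compact and not pluripolar. By \eqref{eq:extremal}, we have $0\le V_K\circ\pi\circ G\le A(K)+T$ on $B_8$. Hence \eqref{eq:fubini}, \eqref{eq:cln} and \eqref{eq:v} give a constant $C_1=C_1(N,\theta)$ such that
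\begin{equation}\label{eq:average}
  \int\Lambda_r\,\dd\mu_K\le C_1T\bigl(A(K)+T\bigr)^{m-1}.
\end{equation}

For large $k$, take $r=r_k$, so that $T=2^k$, and consider the open set
\[
  U_k=\bigl\{b\in\C^{m-1}:\Lambda_{r_k}(b)>C_12^{m-1}2^{km}\bigr\}.
\]
If $K\subset U_k$, then \eqref{eq:average} forces $A(K)\ge2^k$. Let $P$ consist of the points which lie in infinitely many $U_k$ or are not admissible. It is pluripolar by Lemmas~\ref{lem:pluripolar} and~\ref{lem:admissible}. If $b\notin P$, then Proposition~\ref{prop:line} gives
\[
  \sup_{a\in\pi^{-1}(b)}n_F(a,r_k)\le C2^{km}
\]
for all large $k$. The theorem follows from \eqref{eq:dyadic} with $\gamma=m$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dimension}]
We first check that $E_m(F)$ is a Borel set. The values whose fiber has dimension greater than $N-m$ form the image of an analytic subset of $\C^N$, hence a $\sigma$-compact set. On its complement, $n_F(\cdot,r)$ is a Borel function by \eqref{eq:king}. Since $n_F(a,\cdot)$ is left continuous, rational $r$ and $\theta$ suffice in the definition of $E_m(F)$.

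We now use the energy method for projections; see \cite[Chapters~8 and~9]{Mat95}. Suppose that the Hausdorff dimension of $E_m(F)$ exceeds some $t\in(2m-4,2m-2)$. By Frostman's lemma, there is a probability measure $\mu$ with compact support in $E_m(F)$ and
\[
  \iint|a-a'|^{-t}\,\dd\mu(a)\,\dd\mu(a')<\infty.
\]
Let $\pi_0$ be the projection onto the first $m-1$ coordinates. Since $t<2m-2$, the mean of $|\pi_0(Ux)|^{-t}$ over the unitary matrices $U$ is a finite constant times $|x|^{-t}$. By Tonelli's theorem, $\pi_*\mu$ has finite $t$-energy for some $\pi=\pi_0\circ U$. Hence $\pi(E_m(F))$ has Hausdorff dimension at least $t$.

On the other hand, this set is pluripolar by Theorem~\ref{thm:projection}. It is therefore polar in $\mathbb R^{2m-2}$, and its dimension is at most $2m-4$ \cite[Section~5.9]{AG01}. This contradiction proves the upper bound.

For equality, apply Theorem~\ref{thm:main}(ii) with $E=\{0\}$, $\rho=1$ and $\tau=\infty$ to obtain a map $F_0\colon\C^2\to\C^2$. The map
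\[
  F(z)=\bigl(F_0(z_1,z_2),z_3,\dots,z_m\bigr),\qquad z\in\C^N,
\]
is nondegenerate and of finite order, and all its fibers over $\{0\}\times\C^{m-2}$ have infinite order. Thus $E_m(F)\supset\{0\}\times\C^{m-2}$.
\end{proof}

\begin{thebibliography}{BPPSS}

\bibitem[AG01]{AG01}
D.~H. Armitage and S.~J. Gardiner, \emph{Classical Potential Theory}, Springer, London, 2001.

\bibitem[BPPSS]{BPPSS}
L.~Buhovsky, I.~Polterovich, L.~Polterovich, E.~Shelukhin and V.~Stojisavljevi\'c, \emph{Persistent transcendental B\'ezout theorems}, arXiv:2307.02937.

\bibitem[Car76]{Car76}
J.~A. Carlson, \emph{A moving lemma for the transcendental Bezout problem}, Ann. of Math. \textbf{103} (1976), 305--330.

\bibitem[Chi89]{Chi89}
E.~M. Chirka, \emph{Complex Analytic Sets}, Kluwer, Dordrecht, 1989.

\bibitem[CS72]{CS72}
M.~Cornalba and B.~Shiffman, \emph{A counterexample to the ``transcendental Bezout problem''}, Ann. of Math. \textbf{96} (1972), 402--406.

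\bibitem[Dem]{Dem}
J.-P. Demailly, \emph{Complex Analytic and Differential Geometry}, online book, Institut Fourier, 2012.

\bibitem[Gri74]{Gri74}
P.~A. Griffiths, \emph{On the Bezout problem for entire analytic sets}, Ann. of Math. \textbf{100} (1974), 533--552.

\bibitem[Gri76]{Gri76}
P.~A. Griffiths, \emph{Entire Holomorphic Mappings in One and Several Complex Variables}, Princeton University Press, 1976.

\bibitem[Gru77]{Gru77}
L.~Gruman, \emph{The area of analytic varieties in $\C^n$}, Math. Scand. \textbf{41} (1977), 365--397.

\bibitem[H\"or94]{Hor94}
L.~H\"ormander, \emph{Notions of Convexity}, Birkh\"auser, Boston, 1994.

\bibitem[Ji95]{Ji95}
S.~Ji, \emph{B\'ezout estimate for entire holomorphic maps and their Jacobians}, Amer. J. Math. \textbf{117} (1995), 395--403.

\bibitem[Kli91]{Kli91}
M.~Klimek, \emph{Pluripotential Theory}, Oxford University Press, 1991.

\bibitem[LG86]{LG86}
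P.~Lelong and L.~Gruman, \emph{Entire Functions of Several Complex Variables}, Springer, Berlin, 1986.

\bibitem[Li98]{Li98}
B.~Q. Li, \emph{On the B\'ezout problem and area of interpolating varieties in $\C^n$, II}, Amer. J. Math. \textbf{120} (1998), 1191--1198.

\bibitem[LT96]{LT96}
B.~Q. Li and B.~A. Taylor, \emph{On the B\'ezout problem and area of interpolating varieties in $\C^n$}, Amer. J. Math. \textbf{118} (1996), 989--1010.

\bibitem[Mat95]{Mat95}
P.~Mattila, \emph{Geometry of Sets and Measures in Euclidean Spaces}, Cambridge University Press, 1995.

\bibitem[MS73]{MS73}
J.~H. Michael and L.~M. Simon, \emph{Sobolev and mean-value inequalities on generalized submanifolds of $\mathbb R^n$}, Comm. Pure Appl. Math. \textbf{26} (1973), 361--379.

\bibitem[MSS81]{MSS81}
R.~E. Molzon, B.~Shiffman and N.~Sibony, \emph{Average growth estimates for hyperplane sections of entire analytic sets}, Math. Ann. \textbf{257} (1981), 43--59.

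\bibitem[Oun01]{Oun01}
M.~Ounaies, \emph{Z\'eros d'applications holomorphes de $\C^n$ dans $\C^n$}, Ark. Mat. \textbf{39} (2001), 375--381.

\bibitem[Sim83]{Sim83}
L.~Simon, \emph{Lectures on Geometric Measure Theory}, Proc. Centre Math. Anal. \textbf{3}, Australian National University, 1983.

\bibitem[Sto72]{Sto72}
W.~Stoll, \emph{A Bezout estimate for complete intersections}, Ann. of Math. \textbf{96} (1972), 361--401.

\end{thebibliography}

\end{document}
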